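\documentclass{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,hyperref}

\newcommand{\R}{\mathbf{R}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\A}{\mathbf{A}}
\newcommand{\Proj}{\mathbf{P}}
\newcommand{\Tor}{\mathbf{T}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\XX}{\mathcal{X}}
\newcommand{\BB}{\mathcal{B}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\KK}{\mathfrak{K}}
\newcommand{\gp}{\mathfrak{p}}
\newcommand{\gP}{\mathfrak{P}}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Nm}{N}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
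\theoremstyle{remark}
\newtheorem*{Notations}{Notations}
\numberwithin{equation}{section}

\begin{document}

\title[Rational points of norm hypersurfaces]{Manin's conjecture for norm hypersurfaces of \'etale algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the Manin--Peyre formula, with equidistribution, for the hypersurfaces over $\Q$ on which the norm form of an arbitrary \'etale algebra equals a product of pairwise non-proportional linear forms.
\end{abstract}

\maketitle

\section{Introduction}

The conjectures of Batyrev, Franke, Manin, Tschinkel and Peyre \cite{FMT,BM,Peyre} predict that a Fano variety of Picard rank $\rho$ has about $cB(\log B)^{\rho-1}$ rational points of anticanonical height at most $B$, once its accumulating subsets are removed. For hypersurfaces of degree $n$, Birch's theorem \cite{Birch} requires a number of variables which is exponential in $n$.

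Equations of the shape
\begin{equation}\label{equation}
\Nm_{K/\Q}(x)=L_1(y)\cdots L_r(y),
\end{equation}
where the $L_i$ are linear, are a classical source of varieties in few variables with a Brauer--Manin obstruction. For a number field $K$, their Hasse principle was studied by Heath-Brown and Skorobogatov \cite{HBS} and by Schindler and Skorobogatov \cite{SS}. Browning and Matthiesen \cite{BrMa} treated any number of linear factors by counting points on the descent varieties with the method of Green, Tao and Ziegler \cite{GT,GTZ}. When the $L_i$ are linearly independent, \eqref{equation} is toric and falls under the work of Batyrev and Tschinkel \cite{BTtoric}. The case $K=\Q(i)$, with four binary forms, leads to the Ch\^atelet surfaces of \cite{BBP}. For split $K$, the problem is close to the correlations of divisor functions studied in \cite{MatDiv} and \cite{Bettin}.

This paper establishes Manin's conjecture for the projective hypersurface \eqref{equation} when $K$ is any \'etale algebra of degree $n$ and $L_1,\dots,L_n$ are any pairwise non-proportional rational linear forms. This includes hypersurfaces of degree $n$ in $n+2$ variables for every $n$. If $K$ is a field, no logarithm appears, and the analytic content of the result is close to that of \cite{BrMa}. The new difficulty arises when $K$ is a product of $s\geqslant2$ fields. We must then factor $L_1(y)\cdots L_n(y)$ into $s$ norms, each of a prescribed order of magnitude. Only a proportion $(\log B)^{1-s}$ of all factorisations qualify, so an asymptotic formula for the full divisor sum says nothing about them.

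We detect these factorisations by Poisson summation over Hecke characters, as in \cite{BTtoric}. Most characters are bounded in absolute value by a sieve. This idea goes back to Hooley \cite{Hooley}; see also \cite{Holowinsky}, and \cite{BTen} for Ch\^atelet surfaces. We show that the sieve wins back more than the lost logarithms as soon as $r\geqslant[K:\Q]$. The other characters lead to correlations of multiplicative functions which vary with $B$. We deduce these from Matthiesen's theorem for fixed functions \cite{Mat} by a diagonal argument. Finally, as in the multi-height count of \cite{Bongiorno} for toric varieties, we work in dilates of a fixed compact set by a one-parameter subgroup and impose primitivity only at the end. This also gives an asymptotic formula in lopsided boxes.

\textbf{Structure.} Section 2 computes the expected constant and states the results. Section 3 contains the estimates for multiplicative functions along linear forms. In Section 4 we apply them to the Poisson formula, first to count integral solutions and then to count rational points.

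\section{Terminology and the main statements}

\subsection{Norm equations}

\begin{Notations}
Let $K=K_1\times\dots\times K_s$ be a product of number fields of degrees $n_1,\dots,n_s$, with $n=\sum n_j\geqslant2$. We write $\OO$ for its maximal order, $\OO_p=\OO\otimes\Z_p$, $\Nm$ for the norm, and $a(m)$ for the number of ideals of $\OO$ of norm $m$. Let $\Tor$ be the torus $\Nm x=1$. Set
$$\zeta_K=\prod_j\zeta_{K_j},\qquad \kappa=\prod_j\operatorname*{Res}_{w=1}\zeta_{K_j}(w),\qquad \gamma_p=\frac{\zeta_p(1)}{\zeta_{K,p}(1)}.$$
Let $\XX$ be the finite group of characters $\beta$ of $\A_\Q^\times/\Q^\times$ such that $\beta\circ\Nm$ is trivial on $\A_K^\times$.

Let $L_1,\dots,L_r\in\Z[y_1,\dots,y_k]$ be pairwise non-proportional non-zero linear forms, where $r\geqslant n$ and $k\geqslant 2$, and let $F=L_1\cdots L_r$. After a unimodular change of variables, the coefficient $c_i$ of $y_1$ in each $L_i$ is non-zero. The forms $R_{ij}=c_iL_j-c_jL_i$, for $i\neq j$, are non-zero and do not involve $y_1$. We fix a finite set of primes $S_0$ containing those which ramify in $K$, divide some $c_i$, or divide all the coefficients of some $R_{ij}$. Implied constants may depend on these data.
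\end{Notations}

Let $Y$ be the affine variety $\Nm x=F(y)\neq0$. Let $dx$ be the volume form attached to a basis of $\OO$. The form $(dx/d\Nm)\wedge dy$ defines a measure $\omega_v$ on $Y(\Q_v)$. For $p\notin S_0$ the norm is surjective on units, and so
\begin{equation}\label{fibre}
\int_{x\in\OO_p,\ \Nm x=b}\frac{dx}{d\Nm}=\gamma_p\,a(p^{v_p(b)})\qquad(b\in\Z_p\setminus\{0\}).
\end{equation}
For $\boldsymbol\beta\in\XX^r$ we define a function on $Y(\Q_v)$ by
$$\boldsymbol\beta_v(x,y)=\prod_i\beta_{i,v}(L_i(y)).$$
Since $F(y)$ is a norm, it only depends on the class of $\boldsymbol\beta$ modulo the diagonal copy of $\XX$.

\begin{definition}
Let $\mathbf m=(m_1,\dots,m_s)$ have positive real entries with sum $r$. We denote by $V(\mathbf m)$ the volume of the polytope of non-negative $r\times s$ matrices $(u_{ij})$ with row sums $1$ and column sums $m_j$, in the coordinates $(u_{ij})_{i,j\geqslant2}$. For $s=1$ it equals $1$.
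\end{definition}

\subsection{The expected constant}

In this subsection $r=n$. Let $X\subset\Proj^{n+k-1}$ be the hypersurface $\Nm x=F(y)$, and let $U$ be its open subset $F\neq0$. At a singular point two conjugates of $x$ and two of the $L_i$ vanish. So the singular locus has codimension at least $3$, and $X$ is normal and geometrically integral, with $\omega_X^{-1}=\OO(k)$. Peyre's invariants are taken on the smooth locus, whose Picard group is the class group $\Cl(X)$; compare \cite{BTpol}. In particular, if $\rho$ is the rank of $\Cl(X)$,
$$\alpha(X)=\frac1{(\rho-1)!}\int_{C_{\mathrm{eff}}(X)^\vee}e^{-\langle\omega_X^{-1},u\rangle}du,\qquad\beta(X)=\sharp H^1(\Q,\Cl(\overline X)).$$

\begin{prop}\label{geometry}
We have
$$\rho=(n-1)(s-1)+1,\qquad\alpha(X)=k^{-\rho}\,V(n_1,\dots,n_s),\qquad\beta(X)=(\sharp\XX)^{n-2},$$
and the Artin $L$-function of $\Cl(\overline X)$ is $\zeta\cdot(\zeta_K/\zeta)^{n-1}$.
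\end{prop}

\begin{proof}
Let $\Sigma=\Hom(K,\overline\Q)$. The variety $\overline U$ is the product of a torus and an open subset of affine space. Its complement consists of the $n^2$ divisors $L_i=x_\sigma=0$. Modulo constants, its units have the basis formed by the $x_\sigma/L_1$ and by $L_2/L_1,\dots,L_{n-1}/L_1$. This gives an exact sequence
$$0\to\Z[\Sigma]\oplus\Z^{n-2}\to\Z[\Sigma]^n\to\Cl(\overline X)\to0,$$
and the $L$-function follows. The group $H^1(\Q,\Cl(\overline X))$ is the kernel of the map induced on $H^2$ by the first arrow. The component of index $n$ of that map is the projection to $H^2(\Q,\Z[\Sigma])$. On $H^2(\Q,\Z)^{n-2}$, the components of index $2,\dots,n-1$ are the restrictions of characters to $K$, and the first is minus their sum. So the kernel is $\XX^{n-2}$.

Permutation modules have trivial $H^1$. Hence $\Cl(X)$ is generated by the divisors $D_{ij}=\{L_i=\Nm_{K_j/\Q}x_j=0\}$, and its dual consists of the integer matrices $(u_{ij})$ with a common row sum $h$ and column sums $n_jh$. Here $h=\langle\OO(1),u\rangle$, and it takes the value $1$.

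Every effective divisor on $\overline X$ is equivalent to a $\Tor$-invariant effective divisor. An invariant prime divisor meeting $\overline U$ is cut out by a form in $y$. Averaging over the Galois group, we see that the $D_{ij}$ generate the effective cone. The integral defining $\alpha(X)$ is therefore $V(n_1,\dots,n_s)\int_0^\infty h^{\rho-1}e^{-kh}dh$.
\end{proof}

Fix a norm $\|\cdot\|$ on $K_\R\times\R^k$. The anticanonical height of $P\in X(\Q)$ is $H(P)=\|(x,y)\|^k$, where $(x,y)\in\OO\times\Z^k$ is a primitive representative. Peyre's local measures $\tau_v$ on $X(\Q_v)$ are given by
$$\int f\,d\tau_\infty=\frac k2\int_{\|(x,y)\|\leqslant1}f\,\omega_\infty,\qquad\int f\,d\tau_p=\Bigl(1-\frac1p\Bigr)^{-1}\int_{(x,y)\text{ primitive}}f\,\omega_p .$$
By Proposition \ref{geometry}, the Tamagawa measure on $X(\A_\Q)$ is
$$\tau=\kappa^{n-1}\tau_\infty\prod_p\Bigl(1-\frac1p\Bigr)\gamma_p^{n-1}\tau_p .$$
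The factor at $p$ has mass $1+O(p^{-2})$, by \eqref{fibre}.

Every $\beta\in\XX$ satisfies $\beta^n=1$, so we may set
$$\BB=\{\boldsymbol\beta\in\XX^n:\beta_1\cdots\beta_n=1\}/\XX .$$
This group has order $\beta(X)$. For $\boldsymbol\beta\in\BB$ the function $\boldsymbol\beta_v$ descends to $U(\Q_v)$. It is the local invariant of the sum of the cyclic algebras $(\beta_i,L_i/L_1)$.

\begin{lemma}\label{positive}
For $\boldsymbol\beta\in\BB$ and $\tau$-almost every adelic point, almost all the factors of $\prod_v\boldsymbol\beta_v$ equal $1$. The set $X(\A_\Q)^\BB$ on which all these products equal $1$ has positive measure.
\end{lemma}

\begin{proof}
For each $i$ we have $\boldsymbol\beta_v=\prod_{j\neq i}(\beta_j/\beta_i)_v(L_j)$. So for $p\notin S_0$, we have $\boldsymbol\beta_p=1$ at the primitive points where $p$ divides at most one $L_i$. By \eqref{fibre}, the other points have measure $O(p^{-2})$. This proves the first claim. Now take $y_0\in\Z^k$ with $L_1(y_0)=0$ and $L_j(y_0)\neq0$ for $j\neq1$. The point $(0:y_0)$ is smooth on $X$, and near it $\boldsymbol\beta_v=\prod_{j\neq1}(\beta_j/\beta_1)_v(L_j(y_0))$. The product of these values over $v$ is $1$, which gives the second claim.
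\end{proof}

\subsection{The main results}

\begin{theorem}\label{main}
Let $r=n$. As $B\to+\infty$,
$$\sharp\{P\in U(\Q):H(P)\leqslant B\}\sim\alpha(X)\beta(X)\,\tau\bigl(X(\A_\Q)^\BB\bigr)\,B(\log B)^{\rho-1}.$$
More generally, for every continuous function $f$ on $X(\A_\Q)$,
$$\frac1{B(\log B)^{\rho-1}}\sum_{P\in U(\Q),\ H(P)\leqslant B}f(P)\longrightarrow\alpha(X)\beta(X)\int_{X(\A_\Q)^\BB}f\,d\tau .$$
\end{theorem}

\begin{example}
For the cubic threefold $x_0(x_1^2+x_2^2)=uv(u+v)$ we get $\rho=3$, $\alpha=1/16$ and $\beta=1$. For the quartic fourfold
$$(x_1^2+x_2^2)(x_3^2+x_4^2)=uv(u+v)(u-v)$$
we get $\rho=4$, $\alpha=1/24$ and $\beta=4$.
\end{example}

We shall deduce Theorem \ref{main} from a count of integral solutions, valid for all $r\geqslant n$. Fix $\mathbf m$ as above and put $d_T=(T^{m_j/n_j})_j\in K_\R^\times$, so that $\Nm d_T=T^r$. Let $\Phi_\infty$ be continuous and compactly supported on $K_\R\times\R^k$. Let $\Phi_p$ be locally constant on $\OO_p\times\Z_p^k$, with $\Phi_p=1$ for $p\notin S_0$. Set
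$$M(T)=\sum_{\substack{(x,y)\in\OO\times\Z^k\\ \Nm x=F(y)\neq0}}\Phi_\infty(x/d_T,y/T)\prod_p\Phi_p(x,y),\qquad I_v(\boldsymbol\beta)=\int\Phi_v\,\boldsymbol\beta_v\,\omega_v,$$
where for $v=p$ the integral is over the points of $Y(\Q_p)$ in $\OO_p\times\Z_p^k$.

\begin{theorem}\label{affine}
As $T\to+\infty$,
$$\frac{M(T)}{T^k(\log T)^{(r-1)(s-1)}}\longrightarrow V(\mathbf m)\,\kappa^{r-1}\sum_{\boldsymbol\beta\in\XX^r/\XX}I_\infty(\boldsymbol\beta)\prod_p\gamma_p^{r-1}I_p(\boldsymbol\beta).$$
\end{theorem}

\section{Multiplicative functions along linear forms}

\subsection{An upper bound from the sieve}

\begin{lemma}\label{sieve}
Fix $C\geqslant1$. Let $g$ be multiplicative, with $0\leqslant g(p)\leqslant n$ for $p\notin S_0$ and $g(p^e)=(e+1)^C$ at all other prime powers. Put
$$\mathcal M=T^k\exp\Bigl(r\sum_{p\leqslant T}\frac{g(p)-1}p\Bigr).$$
Uniformly in $g$, the sum of $g(|F(y)|)$ over the $y\in\Z^k$ with $|y|\leqslant CT$ and $F(y)\neq0$ is $O(\mathcal M)$. Moreover:
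\begin{enumerate}
\item if $T^{-1/4}\leqslant\delta\leqslant1$, the terms with $\min_i|L_i(y)|\leqslant\delta T$ contribute $O(\delta\mathcal M)$;
\item if $z\geqslant 2$ exceeds the primes of $S_0$, the terms with $\ell^2\mid F(y)$ for some prime $\ell>z$ contribute $O(\mathcal M/z+\mathcal M/\log T)$.
\end{enumerate}
\end{lemma}

\begin{proof}
We use the following case of Henriot's uniform Nair--Tenenbaum bound \cite[Corollary 2 and the remark preceding it]{Henriot}. Let $Q$ be a product of $r$ primitive linear polynomials, with coefficients $T^{O(1)}$, leading coefficient $c$ and discriminant $D\neq0$. For an interval $I\subset[-CT,CT]$ of length at least $T^{1/2}$,
$$\sum_{m\in I,\ Q(m)\neq0}g(|Q(m)|)\ll|I|\,T^{-k}\mathcal M\prod_{p\mid cD}\Bigl(1+\frac1p\Bigr)^{O(1)}.$$

Write $y=(y_1,y')$. The $y'$ at which some $R_{ij}$ vanishes contribute $O(T^{k-1/2})$, which is acceptable since $\mathcal M\gg T^k(\log T)^{-r}$. For the other $y'$, apply the bound to $F(\cdot,y')$ divided by its content. The content is bounded and composed of primes of $S_0$, so removing it costs a bounded factor. The product over $p\mid cD$ has bounded mean over $y'$. Indeed, by H\"older's inequality it suffices to treat a single $R_{ij}$, and then the product is at most $\sum_{d\mid R_{ij}(y')}O(1)^{\omega(d)}/d$. This proves the first bound. Taking intervals of length $O(\delta T)$ proves (1).

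For (2), either $\ell^2$ divides some $L_i(y)$, and $y_1$ lies in one class modulo $\ell^2$; or $\ell$ divides two forms $L_i(y)$ and $L_j(y)$, so that $\ell\mid R_{ij}(y')$ and $y_1$ lies in one class modulo $\ell$. For $\ell\leqslant(\log T)^A$, we repeat the argument on these progressions with $\ell$ added to $S_0$, and get $O(\mathcal M/\ell^2)$. There are $O(T^k(\log T)^{-A})$ points $y$ for which $\ell$ can be taken larger. Since $\sum_y g(|F(y)|)^2\ll T^k(\log T)^{O(1)}$, their contribution is acceptable by the Cauchy--Schwarz inequality when $A$ is large.
\end{proof}

\subsection{The saving provided by a Hecke character}

\begin{Notations}
Fix an open subgroup $\mathcal U=\prod\mathcal U_p$ of $\prod\OO_p^\times$, with $\mathcal U_p=\OO_p^\times$ for $p\notin S_0$. From now on $\chi=(\chi_1,\dots,\chi_s)$ is a unitary character of $\A_K^\times/K^\times\mathcal U$. Let $\|\chi\|$ be $2$ plus the norm of its differential on $\Tor(\R)$. For $m$ prime to $S_0$, put $\lambda_\chi(m)=\sum_{\Nm\mathfrak a=m}\chi(\mathfrak a)$. For $t\in\R^s$ with $t_1=0$, put
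$$\chi_t(x)=\chi(x)\prod_j|x_j|_\A^{-it_j}.$$

A field factor $E$ of $K\otimes K$ lies in some $K_j\otimes K_{j'}$. We attach to it the Hecke character
$$\theta_E=(\chi_{j'}\circ\Nm_{E/K_{j'}})\,(\chi_j\circ\Nm_{E/K_j})^{-1}.$$
Set $\Delta_E(\chi)=\min(1,|b|)$ if $\theta_E=|\cdot|_\A^{ib}$ for a real $b$, and $\Delta_E(\chi)=1$ otherwise. For each $j\geqslant2$ we choose one factor $E_j$ of $K_1\otimes K_j$. Note that $|\lambda_\chi|$, $\|\chi\|$ and $\theta_E$ are unchanged when $\chi$ is multiplied by $|\Nm|_\A^{ib}$.
\end{Notations}

The next proposition is where we use $r\geqslant n$. What matters is that the exponent $1+\eta$ is greater than $1$.

\begin{prop}\label{saving}
Let $\eta=3/(8n^2)$ and
$$G(\chi)=\exp\Bigl(-r\sum_{p\leqslant T,\ p\notin S_0}\frac{a(p)-|\lambda_\chi(p)|}p\Bigr).$$
Then
\begin{equation}\label{saving1}
G(\chi)\ll\|\chi\|^{O(1)}\prod_{j=2}^s\bigl(1+\Delta_{E_j}(\chi)\log T\bigr)^{-1-\eta},
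\end{equation}
and for every field factor $E$ of $K\otimes K$,
\begin{equation}\label{saving2}
G(\chi)\ll\|\chi\|^{O(1)}\bigl(1+\Delta_E(\chi)\log T\bigr)^{-1/2}.
\end{equation}
\end{prop}

\begin{proof}
For a prime $\gP$ of $E$, set $u_\gP=1-\Re\theta_E(\gP)\geqslant0$. Let $p\notin S_0$. Ordered pairs of primes of $K$ of norm $p$ correspond to homomorphisms $K\otimes K\to\Q_p$, that is, to primes of $K\otimes K$ of norm $p$. Hence
$$D_p:=a(p)^2-|\lambda_\chi(p)|^2=\sum_E\ \sum_{\gP\subset E,\ \Nm\gP=p}u_\gP .$$
We have $1-\sqrt{1-u}\geqslant u/2+u^2/8$ on $[0,1]$, and $a(p)\leqslant n\leqslant r$. Therefore
\begin{equation}\label{pointwise}
r\bigl(a(p)-|\lambda_\chi(p)|\bigr)\geqslant\frac{D_p}2+\frac{D_p^2}{8n^2}\geqslant\sum_{j\geqslant2}\ \sum_{\gP\subset E_j,\ \Nm\gP=p}\Bigl(u_\gP+\frac{u_\gP^2}{2n^2}\Bigr).
\end{equation}
The second inequality holds because $E_j$ and its transpose in $K_j\otimes K_1$ contribute equally to $D_p$.

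Fix $E$ and write $\Delta=\Delta_E(\chi)$ and $Z=\log(1+\Delta\log T)$. The convexity bound gives $L(1+1/\log T,\theta_E)\ll\|\chi\|^{O(1)}(\Delta+1/\log T)^{-1}$. Taking logarithms in the Euler product, we get
\begin{equation}\label{distance}
\sum_{\Nm\gP\leqslant T}\frac{u_\gP}{\Nm\gP}\geqslant Z-O(\log\|\chi\|).
\end{equation}
With the first inequality of \eqref{pointwise}, this proves \eqref{saving2}.

Suppose that $\Delta\log T\geqslant1$. The primes with $\Nm\gP\leqslant e^{1/\Delta}$ contribute $O(1)$ to \eqref{distance}. This is clear if $\Delta=1$, and otherwise $u_\gP\leqslant\Delta\log\Nm\gP$. Over the remaining primes of norm at most $T$, the sum of $1/\Nm\gP$ is $Z+O(1)$. Using $u^2\geqslant u-1/4$ on those primes, we find
$$\sum_{\Nm\gP\leqslant T}\frac{u_\gP^2}{\Nm\gP}\geqslant\frac34Z-O(\log\|\chi\|).$$
This is also true, trivially, when $\Delta\log T<1$. Inserting it and \eqref{distance} in \eqref{pointwise} gives \eqref{saving1}.
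\end{proof}

\begin{definition}
We call $\chi$ \emph{resonant} if $\theta_E=1$ for every $E$.
\end{definition}

For resonant $\chi$ and $p\notin S_0$, the value $\chi(\gp)$ is the same for all the primes $\gp$ of norm $p$.

\begin{lemma}\label{finite}
A resonant character has finite order after multiplication by some $|\Nm|_\A^{ib}$.
\end{lemma}

\begin{proof}
Let $\Omega/\Q$ be a finite Galois extension splitting $K$. Each homomorphism $K\to\Omega$ gives, by composing $\chi$ with a norm, a Hecke character of $\Omega$. By resonance these are all equal to one character $\theta$, which is then Galois invariant. So $\theta^{[\Omega:\Q]}=\theta\circ\Nm_{\Omega/\Q}$. On $\A_\Q^\times$, the character $\theta$ is a character of finite order times a power of $|\cdot|_\A$. Thus $\theta$ has finite order after a twist. Norm subgroups have finite index in id\`ele class groups, so each $\chi_j$ then has finite order.
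\end{proof}

\subsection{Correlations of a fixed function}

For a multiplicative function $h$ and $(A,q)=1$, write
$$S_h(x;q,A)=\frac qx\sum_{\substack{m\leqslant x\\ m\equiv A\ (q)}}h(m),\qquad\EE_h(x;q)=\frac q{\varphi(q)\log x}\prod_{p\leqslant x,\ p\nmid q}\Bigl(1+\frac{|h(p)|}p\Bigr).$$
We need the following case of the main theorem of \cite{Mat}; see also \cite{LM}.

\begin{theorem}[Matthiesen]\label{matthiesen}
Let $h$ be a complex multiplicative function such that:
\begin{enumerate}
\item $|h(p^e)|\leqslant H^e$ for some constant $H$, and $h(m)\ll_\varepsilon m^\varepsilon$;
\item $\sum_{p\leqslant x}|h(p)|\log p\gg x$ for large $x$;
\item for every $C$ we have $S_h(x';q,A)=S_h(x;q,A)+o(\EE_h(x;q))$, uniformly for $q\leqslant(\log x)^C$, $(A,q)=1$ and $x(\log x)^{-C}\leqslant x'\leqslant x$.
\end{enumerate}
Fix an integer $q_0\geqslant1$, a closed cube $\KK\subset\R^k$, and integral affine forms $\phi_1,\dots,\phi_r$ whose linear parts are pairwise non-proportional and positive on $\KK$. Then there are constants $C_1,C_2>0$ and integers $W=W(T)\leqslant(\log T)^{C_1}$, divisible by $q_0$ and by all primes below $\log\log T$, such that
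\begin{multline*}
\frac1{\Vol(T\KK)}\sum_{y\in\Z^k\cap T\KK}\prod_ih(\phi_i(y))\\
=\int\prod_i\mathbf 1_{w_i\leqslant(\log T)^{C_2}}\,h(w_i)\,S_h\Bigl(T;W,\frac{\phi_i(y)}{w_i}\Bigr)dy+o\bigl(\EE_h(T;1)^r\bigr).
\end{multline*}
Here $y$ runs over $\prod_{p\mid W}\Z_p^k$ in the integral, and $w_i=\prod_{p\mid W}p^{v_p(\phi_i(y))}$.
\end{theorem}

For the rest of this section, we fix a resonant $\chi$ of finite order and a finite set of primes $S\supset S_0$. Let $a_j(p)$ be the number of primes of $K_j$ of norm $p$. Outside $S_0$, the numbers $a_j(p)$ and $\lambda_\chi(p)$ only depend on the Frobenius class $\mathrm{Fr}_p$ in a fixed finite Galois extension of $\Q$.

\begin{definition}
A function $f$ on the primes outside $S$ is \emph{admissible} if $f(p)=\Psi(\mathrm{Fr}_p,\log\log p)$, where $\Psi$ is Lipschitz in the second variable and takes values in $[c,1]$ for some $c>0$. We denote by $h_f$ the multiplicative function with
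$$h_f(p^e)=1\quad(p\in S),\qquad h_f(p)=\lambda_\chi(p)f(p),\quad h_f(p^e)=0\quad(p\notin S,\ e\geqslant2).$$
\end{definition}

\begin{lemma}\label{stable}
If $f$ is admissible, then $h=h_f$ satisfies the hypotheses of Theorem \ref{matthiesen}.
\end{lemma}

\begin{proof}
Only (3) needs a proof. Put $\EE=\EE_h(x;q)$. By Shiu's theorem \cite{Shiu}, we have $S_{|h|}(x'';q,A)\ll\EE$ for $\sqrt x\leqslant x''\leqslant x$. We weight each $m$ by $\log m=\sum_{p^e\|m}\log p^e$ and use this bound for the terms involving the square of a prime. We obtain
$$S_h(x';q,A)=\frac q{x'\log x}\sum_{(l,q)=1}h(l)\sum_{\substack{p\leqslant x'/l\\ pl\equiv A\ (q)}}h(p)\log p+o(\EE).$$
Fix a small $\varepsilon>0$. The terms with $l>x^{1-\varepsilon}$ have $p\leqslant x^\varepsilon$. Summing over $l$ first, we see that they contribute $O(\varepsilon\EE)$. For $l\leqslant x^{1-\varepsilon}$ we use the Siegel--Walfisz theorem for primes with given Frobenius class in a fixed extension, which follows from \cite{Mitsui}. As $\Psi$ is Lipschitz, the inner sum equals
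$$\frac{x'}l\Bigl(\Gamma+o_\varepsilon\Bigl(\frac1{\varphi(q)}\Bigr)\Bigr),$$
where $\Gamma$ depends on $x,l,q,A$ but not on $x'$. After summation over $l$ the errors are $o_\varepsilon(\EE)$. So $S_h(x';q,A)$ is independent of $x'$ up to $O(\varepsilon\EE)+o_\varepsilon(\EE)$.
\end{proof}

\subsection{Correlations of a function which varies with the scale}

\begin{Notations}
For $\sigma\in\C^s$, let $h_{T,\sigma}$ be defined like $h_f$, but with
$$h_{T,\sigma}(p)=\sum_j\ \sum_{\gp\subset K_j,\ \Nm\gp=p}\chi(\gp)\,p^{\sigma_j/\log T}\qquad(p\notin S).$$
Let
$$J(\sigma)=\int_{u_j\geqslant0,\ \sum u_j=1}e^{\sigma\cdot u}\,du_2\cdots du_s .$$
Let $\PP$ be the set of characters $\psi$ of $\A_\Q^\times/\Q^\times$ with $\psi\circ\Nm=\chi$. It is empty or a coset of $\XX$. Its elements have finite order and are unramified outside $S_0$. We view them also as Dirichlet characters, by $\psi(p)=\psi_p(p)$.

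For $p\notin S$ and $y\in\Z_p^k$, let $\varrho_p(y)$ be the product over $i$ of $1$, $a(p)$ or $0$, according as $v_p(L_i(y))$ is $0$, $1$ or at least $2$. For $p\in S$ let $\varrho_p=1$. Let $\mu$ be the product of the probability measures proportional to $\varrho_p\,dy$, a measure on $\widehat\Z^k$. We put
$$C_S=\kappa^r\prod_p\gamma_p^r\int\varrho_p\,dy .$$
The factors with $p\notin S$ are $1+O(p^{-2})$.

Fix a closed cube $\KK$ on which $F$ does not vanish. For a locally constant function $u$ on $\widehat\Z^k$, set
$$\LL_T(u;h)=\frac1{C_S\Vol(T\KK)(\log T)^{r(s-1)}}\sum_{y\in\Z^k\cap T\KK}u(y)\prod_ih(|L_i(y)|).$$
Finally let
$$e_0(y)=\prod_i\ \sum_{\psi\in\PP}\ \prod_{v\in S\cup\{\infty\}}\overline{\psi_v}(L_i(y)),$$
where $\psi_\infty(L_i)$ stands for its constant value on $\KK$.
\end{Notations}

\begin{prop}\label{correlation}
If $u$ only depends on the coordinates in $S$, then for every $\sigma\in\C^s$,
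$$\lim_{T\to\infty}\LL_T(u;h_{T,\sigma})=J(\sigma)^r\int u\,e_0\,d\mu .$$
\end{prop}

\begin{proof}
Assume first that the $\sigma_j$ are real and $\leqslant0$. Let $\xi(w)=\max(0,\min(w,4-w))$, and put
$$f_T(p)=\frac1{a(p)}\sum_ja_j(p)\exp\Bigl(\sigma_j\,\xi\Bigl(\frac{\log p}{\log T}\Bigr)\Bigr),$$
with $f_T(p)=1$ if $a(p)=0$. This function is admissible. It equals $1$ for $p\geqslant T^4$. Both $\log f_T$ and its derivative in $\log\log p$ are $O(\log p/\log T)$. By resonance, $h_{T,\sigma}=h_{f_T}$ on the integers up to $T^2$.

\emph{Step 1: mean values.} Let $W$ be as in Theorem \ref{matthiesen}, where $q_0$ is a multiple of the conductors of the elements of $\PP$. We claim that, uniformly in $A$ and for $x\asymp T$,
\begin{equation}\label{mean}
S_{h_{T,\sigma}}(x;W,A)=\kappa(\log T)^{s-1}\prod_{p\mid W}\gamma_p\cdot\Bigl(J(\sigma)\sum_{\psi\in\PP}\psi(A)+o(1)\Bigr).
\end{equation}
The factor in front of the bracket has the order of $\EE_a(T;W)$. All primes below $\log\log T$ divide $W$, so by Shiu's theorem the integers which are not squarefree are negligible. Expanding in Dirichlet characters $\psi$ modulo $W$, we may therefore use the series
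$$\prod_jL^{(W)}\Bigl(w-\frac{\sigma_j}{\log T},\ \chi_j\cdot\overline\psi\circ\Nm\Bigr),$$
in which the Euler factors above $W$ are removed. By Perron's formula and the convexity bound, its summatory function is the sum of the residues near $w=1$, up to $O(T^{1-c})$ for some $c>0$. Only $O(1)$ characters $\psi$ give a pole. If fewer than $s$ factors have one, the residues are $O(T(\log T)^{s-3/2})$. All $s$ factors have one exactly when $\psi\in\PP$. In that case we integrate on a circle of radius $O(1/\log T)$ and use
$$\frac1{2\pi i}\oint\frac{e^w\,dw}{\prod_j(w-\sigma_j)}=J(\sigma).$$
This gives \eqref{mean}.

\emph{Step 2: fixed functions.} Let $f$ be admissible. Let $T$ tend to infinity along a sequence for which $h_f(m)=(1+o(1))h_{T,\sigma}(m)$, uniformly for $m\ll T$ prime to $W$. Put
$$F_{f,W}(y)=\prod_i\ \prod_{p\mid W,\ p\notin S,\ p\mid L_i(y)}f(p).$$
Then for every locally constant $u$ on $\widehat\Z^k$,
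\begin{equation}\label{fixed}
\LL_T(u;h_f)=J(\sigma)^r\int u\,e_0F_{f,W}\,d\mu+o\Bigl(\int F_{f,W}\,d\mu\Bigr).
\end{equation}
To see this, split $y$ into residue classes on which $u$ is constant, apply Theorem \ref{matthiesen} and Lemma \ref{stable} on each, and insert \eqref{mean}. The product formula gives
$$\psi(|L_i(y)|/w_i)=\overline{\psi_\infty}(L_i)\prod_{p\mid W}\overline{\psi_p}(L_i(y)).$$
For $p\notin S$ and $\psi\in\PP$ we have $\lambda_\chi(p)\overline\psi(p)=a(p)$, and this produces the main term. The conditions $w_i\leqslant(\log T)^{C_2}$ may be dropped. Indeed, the mean of $w_i^{1/4}$ for the measure $F_{f,W}\mu$ is $\ll\prod_{p\mid W}(1+O(p^{-3/4}))=(\log T)^{o(1)}$. The error term is acceptable because $f\leqslant1$ gives $\EE_{h_f}(T;1)^r\ll(\log T)^{r(s-1)}\int F_{f,W}\,d\mu$.

\emph{Step 3: a limiting density.} Apply \eqref{fixed} with $\chi=1$, $f=1$ and $\sigma=0$. The resulting function majorises $|h_{T,\sigma}|$, so
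\begin{equation}\label{domination}
\limsup_T\LL_T(|u|;|h_{T,\sigma}|)\ll\int|u|\,d\mu,
\end{equation}
with a constant independent of $u$. Hence every sequence of values of $T$ tending to infinity has a subsequence $\mathcal T$, and a function $e\in L^\infty(\mu)$, such that
$$\LL_T(u;h_{T,\sigma})\to\int u\,e\,d\mu\qquad(T\in\mathcal T)$$
for all locally constant $u$. Now fix $u$ as in the statement. We must show that $\int ue\,d\mu=J(\sigma)^r\int ue_0\,d\mu$.

\emph{Step 4: the diagonal argument.} Fix $\varepsilon>0$. We choose $T_1<T_2<\cdots$ in $\mathcal T$ by induction. Put
$$F_\nu(y)=\prod_i\ \prod_{p\notin S,\ p\mid L_i(y)}f_{T_1}(p)\cdots f_{T_\nu}(p),\qquad Z_\nu=\int F_\nu\,d\mu,\qquad G_\nu=\frac{F_\nu}{Z_\nu},$$
with $G_0=1$. The function $G_\nu$ is a finite product of independent local factors of mean $1$.

Let $T_\nu\to\infty$, the earlier terms being fixed. At each prime, the local factor of $G_\nu$ tends to that of $G_{\nu-1}$. For $T_{\nu-1}^4<p\leqslant T_\nu^4$, its mean square is $1+O(p^{-1}(\log p/\log T_\nu)^2)$. Thus $G_\nu$ stays bounded in $L^2(\mu)$ and tends weakly to $G_{\nu-1}$. We may therefore choose $T_\nu$ so that
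$$\Bigl|\int ue\,(G_\nu-G_{\nu-1})\,d\mu\Bigr|\leqslant2^{-\nu}\varepsilon,\qquad\Bigl|\LL_{T_\nu}(uG_{\nu-1};h_{T_\nu,\sigma})-\int ueG_{\nu-1}\,d\mu\Bigr|\leqslant\varepsilon .$$
We also ask that $\log\log T_\nu\geqslant T_{\nu-1}^5$ and, using \eqref{domination}, that $\LL_{T_\nu}(G_{\nu-1};|h_{T_\nu,\sigma}|)\ll1$.

The product $f=\prod_\nu f_{T_\nu}$ is admissible, since $\sum_{T_\nu^4\geqslant p}\log p/\log T_\nu$ is bounded. Consider the scale $T=T_\nu$. The factors of index less than $\nu$ only affect primes dividing $W$. Those of index greater than $\nu$ multiply $h_f(m)$ by $1+o(1)$ for $m\ll T$. So \eqref{fixed} applies. Moreover $\int F_{f,W}\,d\mu\sim Z_{\nu-1}$, and $ue_0$ is independent of $F_{f,W}$ under $\mu$. Hence
$$Z_{\nu-1}^{-1}\LL_{T_\nu}(u;h_f)\to J(\sigma)^r\int ue_0\,d\mu .$$
On the other hand, by construction,
$$Z_{\nu-1}^{-1}\LL_{T_\nu}(u;h_f)=\LL_{T_\nu}(uG_{\nu-1};h_{T_\nu,\sigma})+o(1)=\int ue\,d\mu+O(\varepsilon)+o(1).$$
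Since $\varepsilon$ is arbitrary, the proposition holds for real $\sigma_j\leqslant0$.

\emph{Step 5: complex $\sigma$.} For $m\ll T$ we have $|h_{T,\sigma}(m)|\leqslant e^{O(|\sigma|)}|h_{T,0}(m)|$. By \eqref{domination}, the entire functions $\sigma\mapsto\LL_T(u;h_{T,\sigma})$ are locally uniformly bounded. Vitali's theorem finishes the proof.
\end{proof}

\section{Counting the solutions of the norm equation}

\subsection{The Poisson formula}\label{poisson}

Suppose for now that $\Phi_\infty$ is smooth, with support in $F\neq0$. Choose $\mathcal U$ so that each $\Phi_p$ is invariant under multiplication of $x$ by $\mathcal U_p$.

We give $(K\otimes\Q_p)^\times$ the measure $d^\times x=\zeta_{K,p}(1)\,dx/|\Nm x|_p$, for which $\OO_p^\times$ has volume $1$. We give $K_\R^\times$ the measure $dx/|\Nm x|$. The group $\A_K^1=\{|\Nm x|_\A=1\}$ receives the quotient measure by $d\log|\Nm x|_\A$. By \cite{Tate}, the map
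$$\A_K^1/K^\times\to\R^{s-1},\qquad x\mapsto(\log|x_j|_\A)_{j\geqslant2},$$
has compact kernel and sends this measure to $\kappa$ times the Lebesgue measure.

Let $y\in\Z^k$ with $F(y)\neq0$. Consider the function on $\A_K^1$ equal to
$$\Phi_\infty(x_\infty/d_T,y/T)\prod_p\Phi_p(x_p,y)$$
if $\Nm x_\infty=F(y)$, and $x_p\in\OO_p$ and $|\Nm x_p|_p=|F(y)|_p$ for all $p$, and equal to $0$ elsewhere. It is smooth and compactly supported. Its sum over $K^\times$ is the contribution of $y$ to $M(T)$. Poisson summation gives
\begin{equation}\label{spectral}
M(T)=\frac1\kappa\sum_\chi\int_{\R^{s-1}}\chi_{t,\infty}(d_T)\,\Sigma_T(\chi_t)\,\frac{dt_2\cdots dt_s}{(2\pi)^{s-1}} .
\end{equation}
Here $\chi$ runs through representatives of the characters modulo all twists by $\prod_j|x_j|_\A^{ib_j}$, and
\begin{gather*}
\Sigma_T(\chi)=\sum_{y\in\Z^k,\ F(y)\neq0}\lambda_\infty(y/T;\chi)\prod_p\lambda_p(y;\chi),\\
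\lambda_\infty(y;\chi)=\int_{\Nm x=F(y)}\Phi_\infty\,\chi_\infty\,\frac{dx}{d\Nm},\qquad\lambda_p(y;\chi)=\int_{\substack{x\in\OO_p\\ |\Nm x|_p=|F(y)|_p}}\Phi_p\,\chi_p\,d^\times x .
\end{gather*}

Let $p^e\|F(y)$. Then $\lambda_p(y;\chi)=\lambda_\chi(p^e)$ for $p\notin S_0$, and $\lambda_p(y;\chi)\ll(e+1)^n$ for all $p$. The fibre $\Nm x=F(y)$ is a coset of $\Tor(\R)$, and $dx/d\Nm$ is a translate of a fixed Haar measure. So $\lambda_\infty\ll_A\|\chi\|^{-A}$ for every $A$. Lemma \ref{sieve} now yields
\begin{equation}\label{bound}
\Sigma_T(\chi)\ll_AT^k(\log T)^{r(s-1)}\|\chi\|^{-A}G(\chi).
\end{equation}

Cut each copy of $\R^{s-1}$ in \eqref{spectral} into unit cubes. A character of level $\mathcal U$ on $\A_K^1$ is determined, up to finitely many choices, by its differential on $\Tor(\R)$. So the number of cubes on which $\|\chi_t\|\leqslant x$ grows polynomially in $x$. Passing from $\chi$ to $\chi_t$ multiplies $\theta_{E_j}$ by $|\cdot|_\A^{-it_j}$. Hence the product in \eqref{saving1} has integral $O((\log T)^{1-s})$ on each cube. It follows that
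\begin{equation}\label{integral}
\sum_\chi\int\|\chi_t\|^{-A}G(\chi_t)\,dt\ll(\log T)^{1-s}
\end{equation}
for large $A$.

Whenever possible, choose the representative $\chi$ with $\theta_{E_j}=1$ for all $j\geqslant2$. Let $\Xi$ be the set of these representatives. For $1\leqslant R\leqslant\log T$, the same computation bounds the part of \eqref{integral} outside
$$\chi\in\Xi,\qquad|t|\leqslant R/\log T$$
by $O(R^{-\eta}(\log T)^{1-s})$. If $\chi\in\Xi$ is not resonant, \eqref{saving2} shows that $G(\chi_t)\to0$ uniformly for $|t|\leqslant R/\log T$. By Lemma \ref{finite}, we may take the resonant representatives of finite order. Then $\chi_\infty(d_T)=1$, and there are only finitely many of them. Substituting $t=w/\log T$, we have proved the following.

\begin{prop}\label{reduction}
For fixed $R\geqslant1$, the quotient $M(T)/(T^k(\log T)^{(r-1)(s-1)})$ equals
$$\frac1\kappa\sum_{\chi\ \mathrm{resonant}}\ \int_{|w|\leqslant R}\frac{\Sigma_T(\chi_{w/\log T})}{T^k(\log T)^{r(s-1)}}\,e^{-iw\cdot\mathbf m}\frac{dw_2\cdots dw_s}{(2\pi)^{s-1}}+O(R^{-\eta})+o(1).$$
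\end{prop}

\subsection{Upper bound for the number of solutions near the hyperplanes}

\begin{prop}\label{tail}
Fix $C\geqslant1$. For $T\geqslant2$ and $0<\delta\ll1$, the number of $(x,y)\in\OO\times\Z^k$ with
$$\Nm x=F(y)\neq0,\qquad|x/d_T|\leqslant C,\qquad|y|\leqslant CT,\qquad\min_i|L_i(y)|\leqslant\delta T$$
is $O\bigl(\delta^{1/2}T^k(\log T)^{(r-1)(s-1)}+T^{k-1/5}\bigr)$.
\end{prop}

\begin{proof}
Each $y$ gives $O_\varepsilon(T^\varepsilon)$ solutions, by the divisor bound and the unit theorem. So we may assume that $\min_i|L_i(y)|\asymp\delta'T$, with $\delta'$ dyadic between $T^{-1/4}$ and $\delta$. Then $|F(y)|\gg(\delta'T)^r$, and all conjugates of $x/d_T$ have absolute value between $c\delta'^r$ and $O(1)$, for some $c>0$. For each $y$, the relevant part of the fibre is thus majorised by $O(\log(2+1/\delta')^n)$ translates of a fixed smooth bump function on $\Tor(\R)$. Translation does not change the absolute value of its Fourier transform. We apply Poisson summation as in \S\ref{poisson}, then Lemma \ref{sieve} and \eqref{integral}. The count is
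$$\ll\delta'\log(2+1/\delta')^n\,T^k(\log T)^{(r-1)(s-1)},$$
and it remains to sum over $\delta'$.
\end{proof}

The same covering shows that bounded subsets of $Y(\R)$ have finite measure. By approximation, it is therefore enough to prove Theorem \ref{affine} under the assumption made in \S\ref{poisson}. The theorem then extends to bounded, compactly supported $\Phi_\infty$ which are continuous $\omega_\infty$-almost everywhere.

\subsection{The contribution of the resonant characters}

\begin{lemma}\label{resonant}
Let $\chi$ be resonant of finite order and let $w$ be fixed. Then the quotient $\Sigma_T(\chi_{w/\log T})/(T^k(\log T)^{r(s-1)})$ tends to
$$\kappa^rJ(iw)^r\sum_{\boldsymbol\psi\in\PP^r}\ \prod_v\gamma_v^r\int\lambda_v(y;\chi)\prod_i\overline{\psi_{i,v}}(L_i(y))\,dy,$$
where $\gamma_\infty=1$ and $y$ runs over $\R^k$ or $\Z_p^k$.
\end{lemma}

\begin{proof}
Put $t=w/\log T$, and let $S$ be the set of primes up to a large $z$. If no prime $p>z$ has $p^2\mid F(y)$, then
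$$\prod_{p\notin S}\lambda_p(y;\chi_t)=\prod_ih_{T,iw}(|L_i(y)|).$$
By Lemma \ref{sieve}(2), making this replacement for all $y$ changes the normalised sum by $O(1/z)+o(1)$.

Next we restrict to $v_p(F(y))\leqslant N$ for all $p\in S$. This costs $O_z(1/N)$, by Lemma \ref{sieve} with $C$ increased by $1$. On the remaining set, $\prod_{p\in S}\lambda_p(y;\chi_t)$ tends uniformly to the locally constant function $\prod_{p\in S}\lambda_p(y;\chi)$. Likewise $\lambda_\infty(y;\chi_t)$ tends uniformly to the continuous function $\lambda_\infty(y;\chi)$, which we approximate by step functions on small cubes.

Now apply Proposition \ref{correlation}, and let $N$ and then $z$ tend to infinity. The factors with $p>z$ are $1+O(p^{-2})$, both in $C_S$ and in the stated product, so the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{affine}]
Insert Lemma \ref{resonant} in Proposition \ref{reduction}, using \eqref{bound} for dominated convergence, and let $R\to\infty$. The function $J(iw)$ is the Fourier transform of a simplex, and $r\geqslant2$. So $J(iw)^r$ is integrable, and
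$$\int_{\R^{s-1}}J(iw)^re^{-iw\cdot\mathbf m}\frac{dw_2\cdots dw_s}{(2\pi)^{s-1}}=V(\mathbf m).$$

It remains to sum over $\chi$ and $\boldsymbol\psi\in\PP^r$. Write $\psi=\psi_1$ and $\beta_i=\psi/\psi_i$. Then $\boldsymbol\beta$ runs over the elements of $\XX^r$ with $\beta_1=1$, which represent $\XX^r/\XX$. Every character $\psi\circ\Nm$ is resonant. We may let $\psi$ run over all characters of finite order unramified outside $S_0$, since the terms for which $\psi\circ\Nm$ is non-trivial on $\mathcal U$ vanish. These $\psi$ form the dual group of $\prod_{p\in S_0}\Z_p^\times$. At each place we have
$$\chi_v(x)\prod_i\overline{\psi_{i,v}}(L_i(y))=\psi_v\Bigl(\frac{\Nm x}{F(y)}\Bigr)\prod_i\beta_{i,v}(L_i(y)).$$

At the real place $\Nm x=F(y)$, and the local integral is $I_\infty(\boldsymbol\beta)$. For $p\notin S_0$, it is $\gamma_p^{-1}I_p(\boldsymbol\beta)$ by \eqref{fibre}. For $p\in S_0$, consider the image of $\Phi_p\,d^\times x$ under $x\mapsto\Nm x/F(y)\in\Z_p^\times$. Its density at $1$, with respect to the Haar probability measure, is
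$$\gamma_p^{-1}\int_{\Nm x=F(y)}\Phi_p\,\frac{dx}{d\Nm}.$$
By Fourier inversion, the sum over $\psi$ turns the local integrals at $S_0$ into $\prod_{p\in S_0}\gamma_p^{-1}I_p(\boldsymbol\beta)$. This is the formula of Theorem \ref{affine}.
\end{proof}

\subsection{M\"obius inversion and conclusion}

\begin{proof}[Proof of Theorem \ref{main}]
By density, it suffices to treat $f=\prod_vf_v$, where $f_\infty$ is continuous, each $f_p$ is locally constant, and $f_p=1$ outside $S_0$, which we may enlarge. Take $r=n$ and $\mathbf m=(n_1,\dots,n_s)$, so that $d_T=T$. Let $\Phi_\infty$ be $f_\infty$ times the indicator function of the unit ball. For $p\in S_0$, let $\Phi_p$ be $f_p$ times the indicator function of the primitive vectors. With $T=B^{1/k}$ and $\mu_{\mathrm M}$ the M\"obius function,
$$\sum_{P\in U(\Q),\ H(P)\leqslant B}f(P)=\frac12\sum_{(d,S_0)=1}\mu_{\mathrm M}(d)\,M(T/d).$$
Proposition \ref{tail} gives $M(T/d)\ll d^{-k}T^k(\log T)^{\rho-1}$. Since $k\geqslant2$, we may apply Theorem \ref{affine} term by term. This produces the factor $\prod_{p\notin S_0}(1-p^{-k})$.

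If $\beta_1\cdots\beta_n\neq1$, this character is ramified at some $p\in S_0$. Scaling $(x,y)$ by $\Z_p^\times$ then shows that $I_p(\boldsymbol\beta)=0$. So only the classes $\boldsymbol\beta\in\BB$ remain. For these, $\boldsymbol\beta_p$ is invariant under scaling. Hence for $p\notin S_0$ the product $(1-p^{-k})I_p(\boldsymbol\beta)$ is the integral over primitive vectors. By the definition of $\tau$, our sum is therefore
$$\Bigl(\frac{V(n_1,\dots,n_s)}k\sum_{\boldsymbol\beta\in\BB}\int f\prod_v\boldsymbol\beta_v\,d\tau+o(1)\Bigr)B\Bigl(\frac{\log B}k\Bigr)^{\rho-1}.$$
By orthogonality, the sum over $\BB$ equals $\beta(X)\int_{X(\A_\Q)^\BB}f\,d\tau$. Proposition \ref{geometry} identifies the remaining constant with $\alpha(X)$. For $f=1$ the main term is non-zero by Lemma \ref{positive}, and the theorem follows.
\end{proof}

\end{document}
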